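\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{model}[thm]{Model}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ntr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Dimension-free matrix superconcentration inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

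\begin{abstract}
We determine, up to logarithmic factors, the scale of exponential
concentration of the spectral norm of every symmetric Gaussian matrix with
independent centered entries whose variances have constant row sums. This
scale is an explicit function of the return probabilities of the random walk
defined by the variances. The upper bound holds with a universal constant in
every dimension: the norm never fluctuates by more than the Tracy-Widom scale,
and fluctuates less when the walk spreads. We also prove upper bounds for
arbitrary variance patterns and for isotropic matrices with dependent entries.
These results address a problem of Brailovskaya and Van Handel. They arise
from a Hardy inequality on Gaussian space, which forces eigenvectors at the
spectral edge to have high Hermite degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real symmetric $n\times n$ matrix with independent centered
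Gaussian entries, whose variances form an arbitrary matrix $S=(s_{ij})$. We
ask how much the spectral norm $\|X\|$ fluctuates. Write
$$
	\sigma^2:=\max_i\sum_j s_{ij},\qquad\qquad
	\sigma_*^2:=\max_{i,j}s_{ij}.
$$
Gaussian concentration bounds the fluctuations by $O(\sigma_*)$, for every
pattern and in every dimension. This can be far from the truth. For the
Gaussian orthogonal ensemble (GOE), we have $\sigma^2=n$ and $\sigma_*=1$,
while the extreme eigenvalues fluctuate on the scale $n^{-1/6}$ \cite{TW96}.
An improvement of this kind is known as superconcentration \cite{Cha14}.

Brailovskaya and Van Handel showed that the GOE scale has a counterpart for
all patterns \cite[Theorem 3.4]{BvH24}.

\begin{thm}[\cite{BvH24}]
\label{thm:bvh}
For $0\le t\le(\sigma/\sigma_*)^{4/3}$ and a universal constant $c>0$,
$$
	\PP\big[\|X\|>2\sigma+\sigma_*^{4/3}\sigma^{-1/3}t\big]
	\le\frac{n\sigma_*^2}{c\sigma^2}\,e^{-ct^{3/2}}.
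$$
\end{thm}

This limits how far $\|X\|$ can exceed $2\sigma$, but it does not settle the
size of the fluctuations. It says nothing about the lower tail, and the window
that it allows is wider than $\sigma_*$ once
$\log(n\sigma_*^2/\sigma^2)\gg(\sigma/\sigma_*)^{1/2}$. Moreover, the
fluctuations depend on features of $S$ that $\sigma$ and $\sigma_*$ do not
detect.

\begin{example}
\label{ex:intro}
Give the entries of a square non-self-adjoint matrix unit variance, except in
the first row where the variance is $1+\theta^2$. For $\theta>1$ the norm has
fluctuations of order $\sigma_*$, so there is no superconcentration
\cite{Pau07}. In the other direction, Sodin \cite{Sod10} found that the edge
of a band matrix of random signs with size $N$ and bandwidth $W\ll N^{5/6}$
has the natural scale $\sigma W^{-4/5}$. This is much finer than the scale
$\sigma W^{-2/3}$ of Theorem~\ref{thm:bvh}.
\end{example}

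Such examples led to the problem, posed in \cite[\S 1.2.2]{BvH24}, of
understanding when a nonhomogeneous matrix is superconcentrated and by how
much. For all patterns with constant row sums, we find the scale of
exponential concentration up to logarithmic factors. For all other patterns,
we give an explicit upper bound.

\subsection{Main results}

We use the following normalization of the diagonal.

\begin{model}
\label{mod}
$X$ is symmetric with $X_{ij}=\sqrt{(1+1_{i=j})s_{ij}}\,\xi_{ij}$. Here
$\xi_{ij}=\xi_{ji}$ are independent $N(0,1)$ variables for $i\ge j$, and
$S\ne0$ is a symmetric matrix with nonnegative entries.
\end{model}

Rectangular matrices $Y$ are included by taking
$X=\big(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\big)$. Let
$\|Z\|_{\psi_1}:=\inf\{b>0:\EE e^{|Z|/b}\le2\}$. We measure the fluctuations
by
$$
	\Delta(X):=\big\|\,\|X\|-\EE\|X\|\,\big\|_{\psi_1}.
$$
Thus $\Var\|X\|\le2\Delta(X)^2$, and $\|X\|$ deviates from its mean by more
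than $t\Delta(X)$ with probability at most $2e^{-t}$. For a matrix $T$ with
nonnegative entries, define
$$
	p_\ell:=\max_{i,j}(T^\ell)_{ij},\qquad\qquad
	\beta_T(m):=\sum_{\ell=1}^m p_\ell\log\frac{em}{\ell}.
$$

\subsubsection{Regular patterns}

We call $S$ \emph{regular} if $\sum_js_{ij}=\sigma^2$ for every $i$. Then
$T=S/\sigma^2$ is the transition matrix of a random walk, and $p_{2\ell}$ is
its largest return probability at time $2\ell$. Our main result is the
following.

\begin{thm}[Regular patterns]
\label{thm:reg}
Let $X$ be as in Model \ref{mod} with $S$ regular. Let $T=S/\sigma^2$, and let
$m$ be the largest integer such that $m^2\beta_T(m)\le1$. Then
$$
	\frac{1}{\log^5(en)}\,\frac{\sigma}{m^2}
	\;\lesssim\;\Delta(X)\;\lesssim\;\frac{\sigma}{m^2}.
$$
\end{thm}

Such an $m\ge1$ exists as $p_1\le1$. We always have
$p_\ell\le\sigma_*^2/\sigma^2$ and $\sum_{\ell\le m}\log(em/\ell)\le2m$, so
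that $m\gtrsim(\sigma/\sigma_*)^{2/3}$. This gives a dimension-free extremal
property of the GOE.

\begin{cor}
\label{cor:tw}
For every regular pattern, $\Var\|X\|\lesssim\sigma_*^{8/3}\sigma^{-2/3}$.
\end{cor}

The scale in Theorem \ref{thm:reg} is unchanged if $X$ is replaced by the
direct sum $X^{\oplus k}$ of $k$ independent copies. It also describes the
largest variance in this family.

\begin{cor}
\label{cor:sum}
In the setting of Theorem \ref{thm:reg},
$$
	\frac{1}{\log^{10}(en)}\,\frac{\sigma^2}{m^4}\;\lesssim\;
	\sup_{k\ge1}\Var\|X^{\oplus k}\|\;\lesssim\;\frac{\sigma^2}{m^4}.
$$
\end{cor}

\begin{example}
Index $X$ by $(\mathbb{Z}/N\mathbb{Z})^d$, and let
$s_{ij}=1_{|i-j|_\infty\le W}$ with $1\le W<N/2$. The local limit theorem
gives $p_\ell\asymp(W\sqrt\ell)^{-d}+N^{-d}$. Hence, with constants depending
on $d$,
$$
	\frac1{m^2}\asymp N^{-2d/3}+
	\begin{cases}
	W^{-4/5}&\text{if }d=1,\\
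	W^{-2}\log^2(2W)&\text{if }d=2,\\
	W^{-d}\log(2W)&\text{if }d\ge3.
	\end{cases}
$$
For $d=1$ we obtain both scales of \cite{Sod10}, and the crossover at
$W=N^{5/6}$, with no restriction on the size of $N$.
\end{example}

\subsubsection{Arbitrary patterns}

Call $(g,z)\in(0,\infty)^n\times(0,\infty)$ \emph{admissible} if
\begin{equation}
\label{eq:adm}
	\frac1{g_i}+\sum_js_{ij}g_j\le z\quad\text{for all }i,
\end{equation}
and associate to it the matrix
$$
	T_{ij}:=g_is_{ij}g_j.
$$
The pair $g\equiv1/\sigma$, $z=2\sigma$ is always admissible and gives
$T=S/\sigma^2$. Let $\lambda\le2\sigma$ be the infimum of all admissible $z$.
When $S$ has zero diagonal, $\lambda$ is the norm of the free model
$X_{\rm free}$ by Lehner's formula \cite{Leh99,BBV23}.

\begin{thm}[Arbitrary patterns]
\label{thm:gen}
Let $X$ be as in Model \ref{mod} and $m\in\mathbb N$. Suppose there is an
admissible pair with $z\le(1+m^{-2})\lambda$ and $m^2\beta_T(m)\le1$. Then
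$$
	\Delta(X)\lesssim\frac{\lambda\log(2m)}{m^2},\qquad\qquad
	\lambda-\EE\|X\|\lesssim\frac{\lambda\log^2(2m)}{m^2}.
$$
\end{thm}

For $z>\lambda$ there is a smallest admissible vector $g(z)$, which satisfies
\eqref{eq:adm} with equality (see section \ref{sec:gen}). It is the diagonal
of the free resolvent. This choice gives two convenient criteria.

\begin{cor}
\label{cor:gen}
Let $X$ be as in Model \ref{mod}.
\begin{enumerate}[a.]
\item If $K\ge1$ and $g_i(z)\le K/\sigma$ for all $i$ and $z>\lambda$, then
$$
	\Delta(X)\lesssim K^{8/3}\sigma_*^{4/3}\sigma^{-1/3}
	\log(2\sigma/\sigma_*).
$$
\item Suppose $[n]$ is partitioned into classes of size at least $r\ge2$, and
that $s_{ij}$ depends only on the classes of $i$ and $j$. Then
$\Delta(X)\lesssim\sigma r^{-2/3}\log r$.
\end{enumerate}
\end{cor}

Thus superconcentration holds whenever $\sigma_*\ll\sigma$ and the free
resolvent stays of order $1/\sigma$ up to the edge. In the first model of
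Example \ref{ex:intro}, this is the case for each fixed $\theta<1$. The same
parameter also bounds the norm itself.

\begin{thm}[Norm bound]
\label{thm:norm}
For $X$ as in Model \ref{mod}, every admissible pair $(g,z)$, and every
$m\in\mathbb N$, we have
$$
	\PP\big[\|X\|>(1+Cm^{-2})z\big]\le
	Cn\exp\bigg(-\frac{2}{m^2\beta_T(m)}\bigg).
$$
\end{thm}

The crude estimate $\beta_T(m)\le2m\sigma_*^2/\sigma^2$ for $T=S/\sigma^2$
recovers Theorem \ref{thm:bvh} with a larger prefactor. Any decay of $p_\ell$
improves the exponent.

\subsubsection{Dependent entries}

Independence is not needed for the bound of Corollary \ref{cor:tw}. Following
\cite{BBV23}, let $v^2$ be the norm of the covariance matrix of the entries of
$X$.

\begin{thm}[Isotropic matrices]
\label{thm:iso}
Let $X$ be any real symmetric matrix with centered jointly Gaussian entries
such that $\EE X^2=\sigma^2\mathbf 1$ with $\sigma>0$. Then
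$\Delta(X)\lesssim v^{4/3}\sigma^{-1/3}$.
\end{thm}

\subsubsection{Hardy inequality and outline}

Multiplication by $X$ changes the Hermite degree of a function by one. At low
degree it resembles the adjacency operator of a half-line. By Hardy's
inequality, a vector at the top of the spectrum of the half-line has little
mass near the origin. We show that the resemblance persists up to degree $m$.
Consequently, the gradient of the largest eigenvalue has little mass at low
degree, and this makes the variance small.

\begin{enumerate}[$\bullet$]
\item Section \ref{sec:prin} deduces concentration from a Hardy inequality
and a lower bound on the median, for any Gaussian matrix.
\item Section \ref{sec:ind} proves the Hardy inequality for independent
entries, and derives the results on arbitrary patterns.
\item Section \ref{sec:reg} locates the median without logarithmic loss for
regular and isotropic matrices.
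\item Section \ref{sec:low} proves the lower bound in Theorem \ref{thm:reg}.
\end{enumerate}

\subsection{Discussion and open questions}

\subsubsection{Earlier work}

Variance bounds of the correct order for the classical ensembles were obtained
from tridiagonal models in \cite{LR10}. Eigenvalue rigidity
\cite{EYY12,AEKS20} covers mean-field patterns, with the loss of factors that
grow with $n$. Upper tail bounds for sparse patterns appear in
\cite{EK11,BvH24}. That the random walk $S/\sigma^2$ governs the spectral edge
is the theme of the limit theorems of Sodin \cite{Sod10} and Liu and Zou
\cite{LZ25,LZ26}. We know of no earlier bound for general regular patterns
that improves Gaussian concentration by a power of $\sigma_*/\sigma$ uniformly
in $n$.

Several of our tools are borrowed. The link between superconcentration and
high Hermite degree is due to Chatterjee \cite{Cha14}. Norm bounds through
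creation and annihilation operators were developed by Bandeira, Kunisky,
Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26}; our Lemma \ref{lem:schur} is
a Lehner-type bound in their spirit, with weights that depend on the Hermite
index. The positivity of Chebyshev moments goes back to
\cite{FS10,Sod10,LZ25}, and the test polynomial in section \ref{sec:med} is of
the kind used in coding theory \cite{MRRW77}. The new ingredients are the
Hardy inequality, its passage to spectral functions in Lemma \ref{lem:grad},
and the test function of section \ref{sec:low}.

\subsubsection{What remains open}

Our lower bound comes from the upper tail. It concerns $\Delta(X)$, or the
worst direct sum, and the variance of a single matrix may be smaller. To
determine that variance for every pattern remains open. For irregular patterns
we prove only upper bounds, and these are not sharp for very unbalanced
rectangular matrices. Finally, our proofs use the Gaussian distribution
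throughout.

\subsection{Notation}

We write $\ntr=\frac1n\Tr$, $[n]=\{1,\ldots,n\}$, and $\lambda_1$ for the
largest eigenvalue of $X$. The letters $c,C$ denote positive universal
constants that may change from line to line. We write $x\lesssim y$ for
$x\le Cy$, and $x\asymp y$ if also $y\lesssim x$. Products and inequalities of
vectors are entrywise. The Chebyshev polynomials $U_k$ are defined by
$U_{-1}=0$, $U_0=1$, and $tU_k=U_{k+1}+U_{k-1}$. They satisfy
\begin{equation}
\label{eq:cheb}
	U_jU_k=\sum_{a=0}^{j\wedge k}U_{j+k-2a},\qquad\quad
	|U_k(t)|\le(k+1)\,e^{k\sqrt{(|t|-2)_+}}.
\end{equation}

\section{A superconcentration principle}
\label{sec:prin}

In this section $X=\sum_e\xi_eA_e$ is any finite Gaussian series, with
$\xi_e$ independent $N(0,1)$ and $A_e$ real symmetric.

Let $\cH$ be the space of square-integrable functions of $\xi$ with values in
the real $n\times n$ matrices. Its inner product is
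$\langle\Phi,\Psi\rangle=\EE\Tr\Phi^*\Psi$, and its norm is $\|\cdot\|_2$. We
use the same notation for vector-valued functions. Let $\Pi_k$ be the
projection on the Hermite polynomials of degree $k$. With
$\partial_e^*=\xi_e-\partial_e$, the number operator is
$L=\sum_kk\Pi_k=\sum_e\partial_e^*\partial_e$. Left multiplication by $X$
splits as
$$
	X=D+D^*,\qquad\qquad D:=\sum_eA_e\partial_e^*,
$$
where $D$ raises the degree by one. Define
$$
	\cV(\Phi):=\sum_e\EE\big[\phi_e\,(1+L)^{-1}\phi_e\big],
	\qquad\quad\phi_e:=\Tr A_e\Phi.
$$
Expanding in Hermite polynomials shows that every $f$ in the Gaussian Sobolev
space satisfies
\begin{equation}
\label{eq:var}
	\Var f=\cV(\Phi)\quad\text{whenever }
	\partial_ef=\Tr A_e\Phi\text{ for all }e.
\end{equation}

\begin{defn}
Let $z>0$, $m\in\mathbb N$, and $\delta:=z/m^2$. We say that $X$ satisfies the
\emph{Hardy inequality} $\mathrm H(z,m)$ if every polynomial $\Psi\in\cH$
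satisfies
\begin{equation}
\label{eq:hardy}
	c\,\cV((m+L)\Psi)\le z\langle\Psi,(z-X)\Psi\rangle
	+C\delta^2\|(m+L)\Psi\|_2^2.
\end{equation}
Here $c,C$ are universal constants, for which Corollary \ref{cor:hardy} and
Lemma \ref{lem:isohardy} hold.
\end{defn}

Fix a median $M\ge0$ of $\lambda_1$. One exists because
$\lambda_1\ge X_{11}$.

\begin{thm}[Superconcentration principle]
\label{thm:prin}
Suppose $X$ satisfies $\mathrm H(z,m)$, and let
\begin{equation}
\label{eq:b}
	b^2:=C_0\,\delta\,(\delta+(z-M)_+)
\end{equation}
for a sufficiently large universal constant $C_0\ge1$. Then
\begin{gather}
\label{eq:count}
	\EE\Tr\big[\cosh((X-M)_+/b)-1\big]\le2,\\
\label{eq:conc}
	\big\|\,\|X\|-M\big\|_{\psi_1}\lesssim b.
\end{gather}
In particular, $\Delta(X)\lesssim b$.
\end{thm}

To prove this, we must apply \eqref{eq:hardy} to spectral projections of $X$,
although $L$ does not commute with $X$. We use that the gradient of an
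increasing spectral function is positive semidefinite, and that the
Ornstein-Uhlenbeck semigroup preserves this property.

\begin{lem}
\label{lem:grad}
Suppose $X$ satisfies $\mathrm H(z,m)$. Let $\Phi$ be almost surely positive
semidefinite and commute with $X$, and assume $\Phi,X\Phi\in\cH$. Then
$$
	\cV(\Phi)\lesssim\delta^2\|\Phi\|_2^2+
	\delta\,\|\Phi\|_2\,\|(z-X)_+\Phi\|_2.
$$
\end{lem}

\begin{proof}
Let $\Psi=(m+L)^{-1}\Phi$. The operator $X\Pi_k$ has norm $O(\sqrt{k+1})$,
with a constant depending on the $A_e$. Both sides of \eqref{eq:hardy} are
therefore continuous in $\Phi\in\cH$, so \eqref{eq:hardy} holds for $\Psi$.
Define
$$
	J(k):=2\int_0^\infty e^{-t(m+k)}\tanh(t/2)\,dt.
$$
From $(1+e^{-t})\tanh(t/2)=1-e^{-t}$ and $0\le t-2\tanh(t/2)\le t^3/12$, we
obtain
$$
	J(k)+J(k+1)=\frac{2}{(m+k)(m+k+1)},\qquad
	0\le\frac1{(m+k)^2}-J(k)\le\frac1{2m^4}.
$$
As $X$ couples only adjacent degrees, the identity yields
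$\langle\Psi,X\Psi\rangle=\langle J(L)\Phi,X\Phi\rangle$. Thus
$$
	\langle\Psi,(z-X)\Psi\rangle\le\frac{z}{2m^4}\|\Phi\|_2^2
	+\langle J(L)\Phi,(z-X)\Phi\rangle.
$$
By Mehler's formula, $e^{-tL}\Phi$ is an average of values of $\Phi$, so
$J(L)\Phi$ is positive semidefinite. So is $(z-X)_-\Phi$, because $\Phi$
commutes with $X$. The trace of a product of two such matrices is nonnegative.
Hence
$$
	\langle J(L)\Phi,(z-X)\Phi\rangle\le
	\langle J(L)\Phi,(z-X)_+\Phi\rangle\le
	m^{-2}\|\Phi\|_2\|(z-X)_+\Phi\|_2.
$$
Inserting these estimates in \eqref{eq:hardy} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prin}]
Let $\chi(t)=\cosh((t-M)_+/b)-1$ and $f=\Tr\chi(X)$. Then \eqref{eq:var} holds
with $\Phi=\chi'(X)$, and $\|(z-X)_+\Phi\|_2\le(z-M)_+\|\Phi\|_2$. For $C_0$
large, Lemma \ref{lem:grad} and $b^2(\chi')^2=\chi^2+2\chi$ give
$$
	\Var f\le\tfrac14b^2\|\Phi\|_2^2\le\tfrac14\EE[f^2+2f].
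$$
Since $\PP[f>0]\le\frac12$, we have $(\EE f)^2\le\frac12\EE f^2$, that is,
$\Var f\ge\frac12\EE f^2$. It follows that $\EE f^2\le2\,\EE f$, which proves
\eqref{eq:count}. In particular,
$\PP[\lambda_1\ge M+tb]\le2/(\cosh t-1)$.

Next, let $\Phi$ be the projection on the top eigenspace of $X$, divided by
its rank. This is a subgradient of the convex function $\lambda_1$, so
\eqref{eq:var} holds for $f=\lambda_1$. Put $\tau^2=\Var\lambda_1$. As
$\Tr\Phi^2\le1$ and $|M-\EE\lambda_1|\le\tau$, Lemma \ref{lem:grad} gives
$$
	\tau^2\lesssim\delta^2+\delta\,\EE[(z-\lambda_1)_+^2]^{1/2}
	\lesssim\delta^2+\delta(z-M)_++\delta\tau.
$$
Thus $\tau\lesssim b$, and $\PP[\lambda_1\le M-Cb]\le\frac14$ by Chebyshev's
inequality. The function $t\mapsto\PP[\lambda_1\le t]$ is log-concave by
Pr\'ekopa's theorem \cite{Pre73}, and is at least $\frac12$ at $M$. Therefore
$\PP[\lambda_1\le M-Ctb]\le2^{-t}$ for $t\ge1$.

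We have shown that $\|\lambda_1-M\|_{\psi_1}\lesssim b$. As $\|X\|$ is the
maximum of $\lambda_1(X)$ and $\lambda_1(-X)$, which have the same law,
\eqref{eq:conc} follows.
\end{proof}

\section{The independent case}
\label{sec:ind}

We now let $X$ be as in Model \ref{mod}, and fix an admissible pair $(g,z)$.
The main result of this section is Proposition \ref{prop:hardy}, from which we
deduce Theorems \ref{thm:gen} and \ref{thm:norm}.

The orthonormal Hermite polynomials in $(\xi_{ij})$ are indexed by multigraphs
$F$ on $[n]$, with loops allowed. The degree of the polynomial is the number
of edges $|F|$. Let $\nu_{ij}(F)$ be the multiplicity of the edge $ij$, with
loops counted twice, and let $\deg_jF=\sum_i\nu_{ij}(F)$. Write $\psi_i(F)$
for the Hermite coefficients of a vector-valued function $\psi$. Then
\begin{equation}
\label{eq:D}
	(D\psi)_j(H)=\sum_{i:\,ij\in H}\sqrt{\nu_{ij}(H)s_{ij}}\;\psi_i(H-ij).
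\end{equation}

\begin{prop}
\label{prop:hardy}
Suppose $\beta:=\beta_T(m)\le m^{-2}$. For every $o\in[n]$ and every
polynomial $\psi$ with values in $\mathbb R^n$,
$$
	\frac1{32z}\sum_{i,F}\frac{(m+|F|)^2}{1+|F|}\,s_{io}\,\psi_i(F)^2
	\le\langle\psi,(z-X)\psi\rangle
	+Cz\big(m^{-2}\|\psi\|_2^2+\beta^2\|L\psi\|_2^2\big).
$$
\end{prop}

\begin{cor}
\label{cor:hardy}
If $m^2\beta_T(m)\le1$, then $X$ satisfies $\mathrm H(z,m)$.
\end{cor}

\begin{proof}
We have $\sum_e(\Tr A_eB)^2\le2\sum_{i,o}s_{io}B_{io}^2$ for every matrix $B$.
Apply Proposition~\ref{prop:hardy} to the $o$th column of $\Psi$, and sum over
$o$.
\end{proof}

\subsection{Hardy inequality}

We begin with a weighted Schur test.

\begin{lem}
\label{lem:schur}
For any weights $Z(i,F)>0$ and any polynomial $\psi$,
$$
	\langle\psi,X\psi\rangle\le\sum_{i,F}\psi_i(F)^2\bigg[\frac1{Z(i,F)}
	+\sum_js_{ij}\deg_j(F+ij)\,Z(j,F+ij)\bigg].
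$$
\end{lem}

\begin{proof}
We have
$\langle\psi,X\psi\rangle=2\langle\psi,D\psi\rangle\le
\langle\psi,Z^{-1}\psi\rangle+\langle D\psi,ZD\psi\rangle$. By \eqref{eq:D}
and Cauchy-Schwarz,
$(D\psi)_j(H)^2\le\deg_jH\sum_{i:\,ij\in H}s_{ij}\psi_i(H-ij)^2$. Now
substitute $F=H-ij$.
\end{proof}

Apart from a contribution of the new edge, the weights $Z=g$ give the bound
$z$ plus the potential $\sum_js_{ij}g_j\deg_jF$. We cancel this potential by a
corrector built from the Green function of $T$. A second corrector produces
the Hardy term.

\begin{proof}[Proof of Proposition \ref{prop:hardy}]
Take $Z(i,F)=g_i(1+h(i,F))$, where $h=h'+h''$ and $h',h''\ge0$ are defined
below. Write $k=|F|$. We have $(1+h)^{-1}\le1-h+2h'^2+2h''^2$ and
$\deg_j(F+ij)=1+\deg_jF+1_{i=j}$. By \eqref{eq:adm}, the bracket in Lemma
\ref{lem:schur} is therefore at most $z+(R'+R''+R''')/g_i$, where
\begin{align*}
	R'&=-h'(i,F)+2h'(i,F)^2+\textstyle\sum_jT_{ij}\,h'(j,F+ij),\\
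	R''&=-h''(i,F)+2h''(i,F)^2+\textstyle\sum_jT_{ij}\,h''(j,F+ij),\\
	R'''&=\textstyle\sum_jT_{ij}(\deg_jF+1_{i=j})(1+h(j,F+ij)).
\end{align*}

\emph{The first corrector.} Let $\Gamma=\sum_{\ell=1}^m(1-\frac\ell m)T^\ell$.
Its entries lie in $[0,\beta]$, and
$$
	\Gamma-T\Gamma=T-\frac1m\sum_{\ell=1}^mT^\ell.
$$
Define $h'(\cdot,F)=\Gamma(2\deg F+ke_o)$. The entries of $2\deg F+ke_o$ sum
to $5k$. Hence $h'\le5k\beta$ and $h'(j,F+ij)\le h'(j,F)+5\beta$, so that
$$
	R'\le-2(T\deg F)_i-kT_{io}+\frac{5k\beta}{m}+50k^2\beta^2
	+5\beta\sum_jT_{ij}.
$$

\emph{The second corrector.} Define
$$
	w_k=\frac{m^2\,1_{k<m}}{8(1+k)},\qquad
	u_k=\sum_{\ell\ge1}w_{k+\ell-1}T^\ell e_o,\qquad
	\alpha_k=\sum_{\ell\ge1}w_{k+\ell-1}\,p_\ell.
$$
Then $u_k-Tu_{k+1}=w_kTe_o$, the entries of $u_k$ are at most $\alpha_k$, and
$$
	\sum_{k\ge0}\alpha_k=\frac{m^2}8\sum_{\ell=1}^mp_\ell
	\sum_{r=\ell}^m\frac1r\le\frac{m^2\beta}8\le\frac18.
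$$
Let $a_k=1+8\sum_{r\ge k}\alpha_r\in[1,2]$ and $h''(\cdot,F)=a_ku_k$. Then
$h''\le\frac14$, and $2h''^2\le8\alpha_ku_k=(a_k-a_{k+1})u_k$. Consequently
$$
	R''\le-a_{k+1}(u_k-Tu_{k+1})_i\le-w_kT_{io}.
$$

\emph{Conclusion.} As $1+h(j,F+ij)\le2+5(k+1)\beta$ and $T_{ij}\le\beta$, we
have
$$
	R'''\le2(T\deg F)_i+2\beta+10(k+1)^2\beta^2.
$$
Adding the three estimates and using $\beta\le m^{-2}$ gives
$$
	R'+R''+R'''\le-(w_k+k)T_{io}+5m^{-2}\sum_jT_{ij}
	+C(m^{-2}+k^2\beta^2).
$$
Now divide by $g_i$. By \eqref{eq:adm} we have $1/g_i\le z$,
$\sum_jT_{ij}/g_i\le z$, and $T_{io}/g_i=s_{io}g_o\ge s_{io}/z$. It remains to
note that $w_k+k\ge\frac{(m+k)^2}{32(1+k)}$ for all $k\ge0$.
\end{proof}

\subsection{Norm bound}

Only the nonnegativity of the Hardy term is needed here.

\begin{proof}[Proof of Theorem \ref{thm:norm}]
We may assume $\beta=\beta_T(m)\le m^{-2}$, as the bound is otherwise trivial.
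Let $k=\lfloor1/(m\beta)\rfloor$. By Proposition \ref{prop:hardy} and the
symmetry $\xi\mapsto-\xi$, the compression of $X$ to polynomials of degree at
most $k$ has norm at most $\zeta:=(1+Cm^{-2})z$. Let $\mathsf T_k$ be the
Chebyshev polynomial with $\mathsf T_k(\cos\theta)=\cos k\theta$. In computing
$\mathsf T_k(X/\zeta)e_i$ we may replace $X$ by this compression. Thus
$\EE\Tr\mathsf T_k(X/\zeta)^2\le n$, and Markov's inequality gives
$$
	\PP\big[\|X\|\ge\zeta\cosh(1/m)\big]\le\frac{n}{\cosh^2(k/m)}
	\le4e^2n\,e^{-2/(m^2\beta)}.\qedhere
$$
\end{proof}

\subsection{Arbitrary patterns}
\label{sec:gen}

To use Theorem \ref{thm:prin}, we need a lower bound on the median. Define
vectors $c_a$ by $c_0\equiv1$ and
$$
	c_{q+1}=\sum_{a+a'=q}c_a\cdot Sc_{a'}.
$$

\begin{lem}
\label{lem:free}
For every integer $q\ge2$,
$$
	\lambda\le\Big(1+\frac{C\log q}{q}\Big)\big(\EE\|X\|^{2q}\big)^{1/2q}.
$$
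\end{lem}

\begin{proof}
Let $\theta^{2q}=\EE\|X\|^{2q}$. Since
$\EE X_{ij}X_{kl}=s_{ij}(1_{i=l,j=k}+1_{i=k,j=l})$, Wick's formula expresses
$\EE(X^{2a})_{ii}$ as a sum of nonnegative terms. If we keep only the
noncrossing pairings, and the first term of each covariance, we obtain
$c_a(i)$. Hence $c_a\le\theta^{2a}$ and
$Sc_a\le\theta^{2a}c_1\le\theta^{2a+2}$ for $a\le q$.

Choose $\zeta$ with $(\zeta/\theta)^{2q+2}=(q+1)^3$, and let
$y=\sum_{a=0}^qc_a\zeta^{-2a-1}$. Then
$$
	1+y\cdot Sy-\zeta y=\sum_{\substack{a,a'\le q\\a+a'\ge q}}
	\frac{c_a\cdot Sc_{a'}}{\zeta^{2(a+a'+1)}}
	\le(q+1)^2\Big(\frac\theta\zeta\Big)^{2q+2}=\frac1{q+1}.
$$
As $y\ge1/\zeta$, the pair $(y,(1+\frac1{q+1})\zeta)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Corollary \ref{cor:hardy} and Theorem \ref{thm:prin}, it suffices to show
that $b\lesssim\delta\log(2m)$ and $z-M\lesssim\delta\log^2(2m)$. We may
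assume $M\le z$, so that $\delta\le b\lesssim z/m$. We may then also assume
that $m$ exceeds a large universal constant.

Let $M_*=M\vee\frac z2$ and $q=\lfloor cz/b\rfloor$ with $c$ small, so that
$m\lesssim q\le m^2$. By \eqref{eq:conc},
$$
	\EE\|X\|^{2q}\le M_*^{2q}\,\EE e^{2q|\|X\|-M|/M_*}\le2M_*^{2q}.
$$
Lemma \ref{lem:free} gives $z\le(1+m^{-2})(1+C\frac{\log q}q)M_*$. For large
$m$ this excludes $M_*=\frac z2$, and we obtain $z-M\lesssim b\log m$. Then
\eqref{eq:b} implies $b^2\lesssim\delta b\log m$, and both claims follow.
\end{proof}

For $z>\lambda$, define $g(z)=\sum_ac_az^{-2a-1}$. By induction, its partial
sums are bounded by every $\tilde g$ for which $(\tilde g,z)$ is admissible.
The series therefore converges, is the smallest admissible vector, and
satisfies \eqref{eq:adm} with equality.

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Take $g=g(z)$ with $z>\lambda$. Differentiating the equation for $g$ shows
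that $u=-g'/g>0$ satisfies $u-Tu=g>0$. As $T$ is symmetric with nonnegative
entries, it follows that $\|T\|\le1$.

In case (a), we have $p_1\le K^2\sigma_*^2/\sigma^2$ and
$p_\ell\le\max_i\sum_jT_{ij}^2\le K^4\sigma_*^2/\sigma^2$ for $\ell\ge2$.
Apply Theorem \ref{thm:gen} with
$m=\lfloor(\sigma^2/2K^4\sigma_*^2)^{1/3}\rfloor$ and $z=(1+m^{-2})\lambda$.
If $m=0$, the claim follows from Gaussian concentration.

In case (b), $T^\ell$ is constant on blocks whose sides are at least $r$.
Since $\|T^\ell\|\le1$, we obtain $p_\ell\le1/r$. Apply Theorem \ref{thm:gen}
with $m=\lfloor(r/2)^{1/3}\rfloor$.
\end{proof}

\section{The regular and isotropic cases}
\label{sec:reg}

This section proves the upper bound in Theorem \ref{thm:reg} together with
Theorem \ref{thm:iso}. We normalize $\sigma=1$, take $z=2$, and consider two
cases.
\begin{enumerate}[$\bullet$]
\item \emph{The regular case:} $X$ and $m$ are as in Theorem \ref{thm:reg}.
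\item \emph{The isotropic case:} $X$ is as in Theorem \ref{thm:iso} with
$v\le1$, and $m=\lfloor v^{-2/3}\rfloor$.
\end{enumerate}
For $v>1$, Theorem \ref{thm:iso} follows from Gaussian concentration. In both
cases we have $n\ge m^3$. Indeed, in the first $p_\ell\ge1/n$, and in the
second $n=\EE\Tr X^2\le n^2v^2$.

In view of Theorem \ref{thm:prin}, it suffices to establish $\mathrm H(2,m)$
and the following.

\begin{prop}
\label{prop:med}
In both cases, $M\ge2-Cm^{-2}$.
\end{prop}

We will use the degree-preserving self-adjoint operator
\begin{equation}
\label{eq:E}
	\cE:=D^*D-1=\Big(\sum_eA_e^2-\mathbf 1\Big)
	+\sum_{e,f}A_eA_f\partial_f^*\partial_e.
\end{equation}

\subsection{Hardy inequality}

The regular case is covered by Corollary \ref{cor:hardy}.

\begin{lem}
\label{lem:isohardy}
In the isotropic case, $\cE\Pi_k$ has norm at most $v^2k$, and $X$ satisfies
$\mathrm H(2,m)$.
\end{lem}

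\begin{proof}
The first claim is as in \cite[Proposition 1.3]{BKNPW26}. Given vectors $u_e$,
put $B_a=\sum_e(u_e)_aA_e$. Then
$$
	\Big|\sum_{e,f}\langle A_eu_f,A_fu_e\rangle\Big|
	=\Big|\sum_{a,a',i}(B_a)_{ia'}(B_{a'})_{ia}\Big|
	\le\sum_a\Tr B_a^2\le v^2\sum_e|u_e|^2.
$$
Taking $u_e=\partial_e\psi$ yields
$|\langle\psi,\cE\psi\rangle|\le v^2\langle\psi,L\psi\rangle$.

Thus $D\Pi_k$ has norm at most $1+v^2k/2$. With $y_k=\|\Pi_k\Psi\|_2$, we
obtain
$$
	\langle\Psi,(2-X)\Psi\rangle+v^2\sum_kky_k^2\ge
	y_0^2+\sum_k(y_{k+1}-y_k)^2\ge\frac14\sum_k\frac{y_k^2}{(1+k)^2}
$$
by the classical discrete Hardy inequality. On the other hand, $v^2\le m^{-3}$
implies
$$
	\cV((m+L)\Psi)\le\sum_k\frac{(m+k)^2}{m^3(1+k)}\,y_k^2\le
	\sum_k\bigg(\frac1{(1+k)^2}+\frac{2(m+k)^2}{m^4}\bigg)y_k^2.
$$
As $v^2k\le(m+k)^2/m^4$, these estimates prove \eqref{eq:hardy}.
\end{proof}

\subsection{Chebyshev moments}

Write $\Phi\le\Psi$ if the inequality holds for every Hermite coefficient of
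every matrix entry.

\begin{lem}
\label{lem:cheb}
The following hold.
\begin{enumerate}[a.]
\item In the regular case, $U_r(X)\Psi_0\ge D^r\Psi_0\ge0$ for every constant
matrix $\Psi_0\ge0$. In particular, $\EE\ntr U_r(X)\ge0$.
\item In the isotropic case, $|\EE\ntr U_r(X)|\le6v^2R$ if $1\le r\le R$ and
$v^2R^3\le\frac1{12}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Theta_r=U_r(X)\Psi_0$ and $\Xi_r=\Theta_r-D\Theta_{r-1}$. The Chebyshev
recursion gives $\Xi_0=\Psi_0$, $\Xi_1=0$, and
$\Xi_{r+1}=D^*\Xi_r+\cE\Theta_{r-1}$. Thus
\begin{equation}
\label{eq:rec}
	\Theta_r=\sum_{t=0}^rD^t\Xi_{r-t},\qquad\quad
	\Xi_r=\sum_{t=0}^{r-2}(D^*)^t\cE\Theta_{r-2-t}\quad(r\ge1).
\end{equation}
In the regular case $\sum_eA_e^2-\mathbf 1=\diag(s_{ii})$. By \eqref{eq:E},
the operators $D,D^*,\cE$ all preserve nonnegativity of coefficients, and (a)
follows by induction.

For (b), take $\Psi_0=n^{-1/2}\mathbf 1$. On degrees at most $R$, the operator
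$\cE$ has norm at most $v^2R$, and the powers of $D$ and $D^*$ in
\eqref{eq:rec} have norm at most $(1+v^2R)^{R/2}\le2$. In particular,
$\Pi_r\Theta_r=D^r\Psi_0$ has norm at most $2$. Let
$y=\max_{k<r\le R}\|\Pi_k\Theta_r\|_2$.

The projection $\Pi_k\Xi_r$ involves the components
$\Pi_{k+t}\Theta_{r-2-t}$, and at most one of these is of top degree. Hence
$$
	\|\Pi_k\Xi_r\|_2\le2v^2R(2+Ry)\qquad(1\le r\le R).
$$
For $k<r$, the term $\Xi_0$ does not contribute to $\Pi_k\Theta_r$. Therefore
$y\le4v^2R^2(2+Ry)$, which implies $Ry\le1$. Finally,
$|\EE\ntr U_r(X)|\le\|\Pi_0\Theta_r\|_2=\|\Pi_0\Xi_r\|_2\le6v^2R$.
\end{proof}

\subsection{The median}
\label{sec:med}

By \eqref{eq:count}, few eigenvalues lie above the median. Lemma
\ref{lem:cheb} forces many eigenvalues to lie near $2$. We compare the two
counts.

\begin{proof}[Proof of Proposition \ref{prop:med}]
Suppose $\eta:=2-M\ge Km^{-2}$ for a large constant $K$. Then
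$b\le\eta\le2$. Let $k=\lceil5\eta^{-1/2}\rceil$, so that
$k\le7\eta^{-1/2}\le7m/\sqrt K$. With $\theta=\pi/(k+1)$, define
$$
	P(t)=\sum_{j=0}^{k-1}\frac{\sin(j+1)\theta}{\sin\theta}\,U_j(t),
	\qquad Q(t)=(t-2\cos\theta+k^{-2})P(t)^2.
$$
The coefficients of $P$ lie in $[0,k]$, and $(t-2\cos\theta)P=U_k$. Thus
$Q=U_kP+k^{-2}P^2$. By \eqref{eq:cheb}, we can write $Q=\sum_{r<2k}Q_rU_r$
with
$$
	Q_r\ge0,\qquad\sum_rQ_r\le2k^3,\qquad
	Q_0=\frac{k+1}{2k^2\sin^2\theta}\ge\frac k{20}.
$$
For $K$ large, Lemma \ref{lem:cheb} with $R=2k$ gives in both cases
$$
	\EE\ntr Q(X)\ge\frac k{20}-\frac{24k^4}{m^3}\ge\frac k{40}.
$$

On the other hand, $2-2\cos\theta+k^{-2}\le11k^{-2}\le\eta/2$, so $Q(t)\le0$
for $t\le M+\eta/2$. For $t=M+w\eta$ with $w\ge\frac12$, \eqref{eq:cheb}
yields
$$
	Q(t)\le w\eta\,k^6e^{14\sqrt w}\lesssim k^4(\cosh w-1).
$$
As $b\le\eta$, \eqref{eq:count} implies $\EE\Tr Q(X)\lesssim k^4$. Therefore
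$m^3\le n\lesssim k^3\lesssim K^{-3/2}m^3$, which is impossible for large $K$.
\end{proof}

This completes the proofs of Theorem \ref{thm:iso} and of the upper bound in
Theorem~\ref{thm:reg}.

\section{The lower bound}
\label{sec:low}

We remain in the regular case with $\sigma=1$, so that $T=S$ and $p_\ell$ is
nonincreasing. Let $\Lambda=\log(en)$. In this section $M$ denotes the median
of $\|X\|$, and
$$
	b_*:=\big\|(\|X\|-M)_+\big\|_{\psi_1}\lesssim\Delta(X).
$$
The lower bound in Theorem \ref{thm:reg} is a consequence of the following.

\begin{prop}
\label{prop:low}
$b_*\gtrsim m^{-2}\Lambda^{-5}$.
\end{prop}

The idea is to confine a long random walk to a region of volume $1/p_r$, for a
suitable time scale $r$. Its self-intersections yield a test function whose
energy exceeds $2$.

\subsection{Choice of scale}

We first record the effect of a single large entry. We have
$M\le u:=C\sqrt\Lambda$ by \cite[Theorem 3.5]{BvH24}, which states that
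$\PP[\|X\|>2\sigma+\sigma_*(1+t)]\le2ne^{-t^2/4}$. Some entry of $X$ has
variance at least $p_1$, so
$e^{-Cu^2/p_1}\le\PP[\|X\|\ge2u]\le2e^{-u/b_*}$. Thus
\begin{equation}
\label{eq:single}
	b_*\gtrsim p_1\Lambda^{-1/2}.
\end{equation}

Let $m_1\le m$ be the largest integer with $m_1^2\beta_T(m_1)\le c/\Lambda$,
where $c$ is small. If there is none, \eqref{eq:single} already proves
Proposition \ref{prop:low}. Otherwise, Theorem \ref{thm:norm} gives
$M\le2+Cm_1^{-2}$. Among the powers of two $r\le m_1$, choose one that
maximizes $rp_r$, and write $p=p_r$. Splitting the sum into dyadic ranges, we
find
$$
	\frac1{\Lambda m^2}\lesssim\beta_T(m_1+1)\lesssim
	\Lambda\sum_{\ell\le2m_1}p_\ell\lesssim\Lambda^2rp.
$$
As also $rp\le\beta_T(m_1)$, we have
\begin{equation}
\label{eq:scale}
	rp\gtrsim m^{-2}\Lambda^{-3},\qquad r^3p\le1,\qquad M\le2+Cr^{-2}.
\end{equation}
If $r\le C_1\Lambda$, then \eqref{eq:single} and $p_1\ge p$ again prove the
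proposition. We may thus assume that $r>C_1\Lambda$ for a large universal
constant $C_1$, so that
$$
	\kappa:=4\Lambda/r
$$
is as small as we please.

\subsection{A confined walk}

We first construct the region.

\begin{lem}
\label{lem:rho}
There is a probability vector $\rho$ such that
$$
	e^{-2\kappa}\rho\le S\rho\le e^\kappa\rho,\qquad\quad
	\max_j\rho_j\lesssim p\lesssim\sum_j\rho_j^2.
$$
\end{lem}

\begin{proof}
Since $S^r$ is positive semidefinite, $(S^r)_{oo}=p$ for some $o$. Let
$\ell=r/2$, which is even, and let $\rho$ be proportional to
$$
	\tilde\rho=\sum_{t\ge0}e^{-\kappa|t-\ell|}S^te_o.
$$
Then $S\tilde\rho\le e^\kappa\tilde\rho$ and
$\tilde\rho\le e^\kappa S\tilde\rho+e^{-\kappa\ell}e_o$. Moreover, as
$r\le n$,
$$
	e^{-\kappa\ell}=(en)^{-2}\le\kappa/n\le\kappa\,(S^\ell)_{oo}\le
	\kappa e^\kappa(S\tilde\rho)_o.
$$
This proves the first pair of inequalities.

Write $\rho=\EE S^\tau e_o$, where $\PP[\tau=t]\propto e^{-\kappa|t-\ell|}$.
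Then $\PP[\tau<\ell/2]\le e^{-\kappa\ell/2}\le1/n\le p$. As $p_{r/4}\le4p$ by
the choice of $r$, we obtain $\rho_j\le5p$. Next,
$\sum_j\rho_j^2=\EE(S^{\tau+\tau'})_{oo}$ for an independent copy $\tau'$.
With probability at least $c$, both $\tau$ and $\tau'$ are even and at most
$\ell$. On this event $(S^{\tau+\tau'})_{oo}\ge(S^r)_{oo}=p$.
\end{proof}

On the support of $\rho$, put $\gamma_j^2=\rho_j/(S\rho)_j$. Draw a path
$\omega=(\omega_0,\ldots,\omega_k)$ as follows: $\omega_k$ has law $\rho$, and
the path moves backward from $j$ to $i$ with probability
$s_{ij}\rho_i/(S\rho)_j$. The probability of $\omega$ is
\begin{equation}
\label{eq:path}
	\rho_{\omega_0}\prod_{t=1}^ks_{\omega_{t-1}\omega_t}\gamma_{\omega_t}^2.
\end{equation}
This depends only on the endpoints of $\omega$ and on the multigraph
$F(\omega)$ of its edges. Define $\Psi_k\in\cH$ by its Hermite coefficients
$$
	(\Psi_k)_{ja}(H):=\PP[\omega_k=j,\ \omega_0=a,\ F(\omega)=H]^{1/2}.
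$$
Then $\Psi_k$ has degree $k$ and unit norm, and $\Psi_0=\diag(\rho)^{1/2}$.

\begin{lem}
\label{lem:gain}
We have $\Psi_k\le e^{\kappa k}U_k(X)\Psi_0$ for all $k$. For $2\le k\le1/p$,
$$
	\langle\Psi_k,D\Psi_{k-1}\rangle\ge1-C\kappa^2+ckp.
$$
\end{lem}

\begin{proof}
Fix $(j,a,H)$ of positive probability, and let $\theta_i$ be the conditional
probability that $\omega_{k-1}=i$. By \eqref{eq:D} and \eqref{eq:path},
$$
	(D\Psi_{k-1})_{ja}(H)=\gamma_j^{-1}(\Psi_k)_{ja}(H)
	\sum_i\sqrt{\nu_{ij}(H)\theta_i}.
$$
The sum is at least one, so $\Psi_k\le e^\kappa D\Psi_{k-1}$. The first claim
follows from Lemma~\ref{lem:cheb}(a).

Suppose $\deg_jH\ge2$, which means that the path visits $j$ before time $k$.
Reversing its last excursion from $j$ is an involution that preserves
$(j,a,H)$ and \eqref{eq:path}. If $\nu_{ij}(H)=1$, this involution takes paths
with $\omega_{k-1}=i$ to paths with $\omega_{k-1}\ne i$, so
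$\theta_i\le\frac12$. Hence $\sqrt{\nu_{ij}(H)\theta_i}\ge\sqrt2\,\theta_i$
for every $i$, and the sum is at least $\sqrt2$. We conclude that
$$
	\langle\Psi_k,D\Psi_{k-1}\rangle\ge\sum_j\frac{\rho_j}{\gamma_j}
	+c\sum_j\rho_jq_j,
$$
where $q_j$ is the probability that the backward chain started at $j$ returns
within $k$ steps. As $\rho$ and $S\rho$ are probability vectors,
$$
	\sum_j\frac{\rho_j}{\gamma_j}
	=1-\frac12\sum_j\rho_j(1-\gamma_j^{-1})^2\ge1-C\kappa^2.
$$

The backward chain is reversible for the probability measure
$\pi_j\propto\rho_j(S\rho)_j$. Its return probability at any even time is
therefore at least $\pi_j$. The expected number $N_j$ of returns within $k$
steps thus satisfies $\lfloor k/2\rfloor\pi_j\le N_j\le q_j(1+N_j)$. By Lemma
\ref{lem:rho}, $\pi_j\asymp\rho_j^2/\sum_i\rho_i^2\lesssim p\le1/k$, so
$q_j\gtrsim k\pi_j$. Finally, Cauchy-Schwarz gives
$$
	\sum_j\rho_j\pi_j\gtrsim\frac{\sum_j\rho_j^3}{\sum_j\rho_j^2}
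	\ge\sum_j\rho_j^2\gtrsim p.\qedhere
$$
\end{proof}

\subsection{Exponential moments}

We now turn the gain in energy into a tail estimate.

\begin{proof}[Proof of Proposition \ref{prop:low}]
Let $A$ be a large universal constant, and $K=\lceil A\kappa^2/p\rceil$. By
\eqref{eq:scale} we have $K\kappa\ge A\Lambda^3$. In particular,
$1/\kappa\le K\le2A\kappa^2/p$. Choosing $C_1$ large in terms of $A$ ensures
that $2K\le1/p\le n$.

Let $(a_k)_{K\le k\le2K}$ be the positive unit eigenvector of the adjacency
matrix of a path with $K+1$ vertices, and $\Psi=\sum_ka_k\Psi_k$. Then
$\|\Psi\|_2=1$, and Lemma \ref{lem:gain} gives
$$
	\langle\Psi,X\Psi\rangle\ge2\cos\Big(\frac\pi{K+2}\Big)
	(1-C\kappa^2+cKp)\ge2+(cA-C)\kappa^2.
$$
It also gives $0\le\Psi\le e^{2K\kappa}\sum_{k\le2K}U_k(X)\Psi_0$.

Put $t=K/\kappa$. As $X$ preserves nonnegativity of coefficients,
$\langle\Psi,e^{tX}\Psi\rangle$ can only increase when $\Psi$ is replaced by
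this upper bound. By Jensen's inequality and \eqref{eq:cheb},
$$
	e^{2t+(cA-C)K\kappa}\le\langle\Psi,e^{tX}\Psi\rangle\le
	e^{4K\kappa}(2K+1)^4\,\EE e^{t\|X\|+4K\sqrt{(\|X\|-2)_+}}.
$$
Now use $4K\sqrt x\le2K\kappa+2tx$ and $M\le2+C\kappa^2$. We obtain
$$
	\EE e^{3t(\|X\|-M)_+}\ge(2n)^{-4}e^{(cA-C)K\kappa}>2
$$
for $A$ large. Consequently,
$b_*\ge1/(3t)\gtrsim p/\kappa\asymp rp/\Lambda$, and \eqref{eq:scale}
concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sum}]
The upper bound follows from Theorem \ref{thm:reg}. For the lower bound, let
$\tau^2$ be the supremum of the variances, and let $\mathsf F$ be the
continuous distribution function of $\|X\|$. Choose $x_k$ with
$\mathsf F(x_k)^k=\frac12$. Then $x_k$ and $x_{2k}$ are the quantiles of
$\|X^{\oplus k}\|$ at levels $\frac12$ and $2^{-1/2}$. Chebyshev's inequality
gives $x_{2k}-x_k\le C\tau$. Hence
$$
	\PP[\|X\|>M+Cj\tau]\le1-2^{-2^{-j}}\le2^{-j}
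$$
for all $j\in\mathbb N$. Thus $b_*\lesssim\tau$, and Proposition
\ref{prop:low} applies.
\end{proof}

\end{document}
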